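# Rational surfaces with infinitely many companions: a counterexample to a conjecture of Mazur

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazur conjectured in 1993 that a smooth projective variety over $\mathbb Q$ is determined, up to finitely many possibilities, by its base changes to $\mathbb R$ and to all the fields $\mathbb Q_p$. We disprove this. Over every number field and in every dimension at least 2, we construct infinitely many pairwise non-isomorphic smooth projective rational varieties that are isomorphic over every completion. They have bounded degree, so they also answer a question of Katz and Mazur in the negative. An independent construction gives a counterexample of Kodaira dimension zero.

## 1. Introduction

Let $X$ be a smooth projective variety over a number field $k$. A *companion* of $X$ is a smooth projective $k$-variety $X'$ with $X'_{k_v}\cong X_{k_v}$ for every place $v$. Let $\mathcal S(X)$ be the set of $k$-isomorphism classes of companions.

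**Conjecture** (Mazur [Ma, §5, Conjecture 1]). *For every smooth projective variety $X$ over $\mathbb Q$, the set $\mathcal S(X)$ is finite.*

In the same section Mazur records a weaker question, which arose in conversation with Katz. For fixed $d$, are there only finitely many companions of $X$ that admit a projective embedding of degree at most $d$?

### Previous results

The conjecture holds for curves of genus different from 1, Severi–Brauer varieties, quadrics, varieties of general type, and smooth complete intersections of dimension at least 3 [Ma, §§3–5].

Building on Borel and Serre [BS], Mazur also proved a general conditional result [Ma, §7]. The conjecture for $X$ follows from the finiteness of Tate–Shafarevich groups of abelian varieties, provided that the component group of $\operatorname{Aut}(X_{\overline{\mathbb Q}})$ is finitely presented and satisfies a Galois-equivariant finiteness condition on conjugacy classes of finite subgroups.

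These group-theoretic hypotheses can fail. Lesieutre [Le] constructed a variety whose component group is not finitely generated, and varieties with infinitely many forms split by a quadratic extension. Dinh and Oguiso [DO] found surfaces with non-finitely generated automorphism group and infinitely many real forms. Complex rational surfaces can have infinitely many real forms (Dinh–Oguiso–Yu [DOY]) and a non-finitely generated automorphism group (Dinh–Oguiso–Yu–Zhou [DOYZ]). The last two constructions use very general or transcendental parameters.

None of these works constructs forms that are everywhere locally isomorphic. To my knowledge, both the conjecture and the bounded-degree question have remained open.

### New results

Write $\mathbf A$ for the adele ring of $\mathbb Q$.

**Theorem A.** *Let $D\ge1$. There are an integer $N\geq 1$ and a smooth projective family $\mathcal X\to\mathbb A^N_{\mathbb Q}$ whose fibres $X_t$, for $t\in\mathbb Z^N$, have the following properties.*

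1. *Each $X_t$ is an iterated blow-up of $\mathbb P^2_{\mathbb Q}$. All the $X_t$ embed in one projective space with the same Hilbert polynomial.*
2. *Any two of the $X_t$ are isomorphic over $\mathbb R$, over every $\mathbb Q_p$, and even over $\mathbf A$.*
3. *If $t\ne t'$, then $X_t$ and $X_{t'}$ are not isomorphic over any number field of degree at most $D$.*

**Corollary B.** *For every number field $k$ and every $n\ge2$, there is a smooth projective $k$-rational variety of dimension $n$ with infinitely many pairwise non-isomorphic companions of the same degree.*

Thus Mazur's conjecture is false, and the Katz–Mazur question has a negative answer. If Tate–Shafarevich groups of elliptic curves are finite, then 2 is the smallest possible dimension of a counterexample.

The failure is not confined to uniruled varieties.

**Theorem C.** *There is a smooth projective sixfold over $\mathbb Q$, birational to a product of three K3 surfaces, with infinitely many pairwise non-isomorphic companions.*

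### Method

The strategy has a parallel in Christensen's treatment of local and adelic points of stacks [Ch, §§6–7, 12–13]. He lifts a point of a stack to a chart after a finite étale cover $T$ of the base, and records the descent data in a *cocycle space* built from Weil restrictions. Over adelic rings he assembles such data place by place.

For comparison, consider the classifying stack of $\operatorname{Aut}(X)$, with chart $\operatorname{Spec}\mathbb Q$. A rational point of the cocycle space gives a form of $X$ that is trivial over $T$. If $T$ has an adelic point, every such form is a companion. We choose the cover first (§2). We then build a family of surfaces, parametrized by a Weil restriction, in which a whole lattice of fibres becomes isomorphic over $T$ (§§3–4). Finally we show that these fibres are distinct over the ground field (§5). We write down the isomorphisms directly, so no theorem about stacks is needed.

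The geometric ingredients are the cubic involutions studied by Blanc [Bl], which Bot [Bo] applied to real forms, and Lesieutre's idea of blowing up a subscheme with a complicated stabilizer [Le].

### Notation

Let $G=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. We identify finite $G$-stable sets of geometric points with reduced $\mathbb Q$-subschemes. Let $C\subset\mathbb P^2_{\mathbb Q}$ be the elliptic curve
$$y^2=f(u),\qquad f(u)=u^3-u+1,$$
with origin $O$ at infinity. Its $j$-invariant is $-6912/23$, so its only geometric automorphisms fixing $O$ are $\pm1$. The point $Q=(0,1)$ has infinite order by the Nagell–Lutz theorem, since $u(2Q)=1/4$.

We use Northcott's theorem: $C(\overline{\mathbb Q})$ has only finitely many points of bounded degree and bounded canonical height.

Fix $D\geq1$ and an integer $r$ with $2^r\ge9D$.

## 2. A finite étale cover with an adelic point

Call $d\in\mathbb Q^\times$ *admissible* if $d=f(a)$ for some $a\in\mathbb Q$ such that the point $(a,\sqrt d)$ of $C$ has infinite order. By Northcott's theorem, $f(a)$ is admissible for all but finitely many $a\in\mathbb Q$. An *admissible field* is a field $\mathbb Q(\sqrt{d_1},\dots,\sqrt{d_r})$ of degree $2^r$ with every $d_j$ admissible.

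**Proposition 2.1.** *There is a finite collection $(K_i)_{i\in I}$ of admissible fields such that every completion $\mathbb Q_v$ contains a copy of some $K_i$. The scheme $T=\coprod_i\operatorname{Spec}K_i$ has an $\mathbf A$-point.*

*Proof.* We use Hilbert's irreducibility theorem in the following form [La, Ch. 9].

(H) If $L$ is a number field and none of $h_1,\dots,h_e\in\mathbb Q(w)$ is a square in $\overline{\mathbb Q}(w)$, then for infinitely many positive integers $n$, none of the $h_j(n)$ is a square in $L$.

*Almost all places.* We use an identity of the kind found by Skałba [Sk] and Ulas [Ul]. In $\mathbb Q(w)$ put
$$\tau=f(w),\qquad u_1=w,\qquad u_2=\frac{\tau^2+\tau+1}{\tau^2+\tau},\qquad u_3=\tau u_2 .$$
Then $f(u_3)-\tau^3f(u_2)=(\tau^3-\tau)u_2-(\tau^3-1)=0$. Hence
$$f(u_1)f(u_2)f(u_3)=\big(\tau^2f(u_2)\big)^2. \tag{1}$$

None of the $f(u_e)$ is a square in $\overline{\mathbb Q}(w)$. Indeed, $f(u_1)$ is a cubic polynomial. The polynomial $\tau+1=w^3-w+2$ has simple roots, and at each of them $f(u_2)$ and $f(u_3)$ have a pole of order 3.

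Apply (H) to these three functions $r$ times in succession. Since the $u_e$ are nonconstant, only finitely many specializations give a value that is not admissible. We obtain triples $(d_{j1},d_{j2},d_{j3})$ of admissible numbers, for $1\le j\le r$, such that:

- the product of each triple is a square, by (1);
- no member of the $j$th triple is a square in the field generated by the square roots of the members of the earlier triples.

For each $\epsilon\in\{1,2,3\}^r$, the field $K_\epsilon=\mathbb Q(\sqrt{d_{1\epsilon_1}},\dots,\sqrt{d_{r\epsilon_r}})$ is therefore admissible.

Let $\ell$ be an odd prime at which all the $d_{je}$ are units. The squares have index 2 in $\mathbb Z_\ell^\times$, so each triple contains a square in $\mathbb Q_\ell$. Thus some $K_\epsilon$ embeds in $\mathbb Q_\ell$.

*The remaining places.* Let $M$ be $8$ times the product of the finitely many remaining primes. For every positive integer $n$, the integer $f(Mn)$ is positive and congruent to 1 modulo $M$. It is therefore a square in $\mathbb R$ and in $\mathbb Q_\ell$ for each $\ell\mid M$. Applying (H) to $f(Mw)$, again $r$ times in succession, gives an admissible field that embeds in all these completions. This field and the $K_\epsilon$ form the required collection.

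*The adelic point.* Partition the places into sets $\Sigma_i$, and choose an embedding $K_i\to\mathbb Q_v$ for each $v\in\Sigma_i$. An element of $K_i$ is integral at almost all places. So these embeddings define a homomorphism from $K_i$ to the restricted product $\mathbf A_i$ of the $\mathbb Q_v$ with $v\in\Sigma_i$. Their product is a $\mathbb Q$-algebra homomorphism $\prod_iK_i\to\prod_i\mathbf A_i=\mathbf A$. ∎

## 3. Cubic involutions and tangent directions

Let $x=(u_0,y_0)\in C(\overline{\mathbb Q})$ have infinite order. Let $E_x$ be the projective line of tangent directions to $\mathbb P^2$ at $x$, that is, the exceptional curve of the blow-up of $x$. On $E_x$ we use the coordinate
$$\xi_x=\frac{du}{2y_0\,dy-f'(u_0)\,du}.$$
The direction tangent to $C$ is $\xi_x=\infty$. The line from $x$ to another point $p=(u,y)$ of $C$ has direction $\xi_x=s_x(p)$, where
$$s_x(p)=\frac{u-u_0}{2y_0(y-y_0)-f'(u_0)(u-u_0)}.$$
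As functions on $C$, the numerator has divisor $(x)+(-x)-2(O)$ and the denominator has divisor $2(x)+(-2x)-3(O)$. Hence
$$s_x\text{ has exactly two poles on } C,\text{ at }x\text{ and at }-2x. \tag{2}$$
For $\gamma\in G$ we have $\gamma(s_x(p))=s_{\gamma x}(\gamma p)$.

Now let $K$ be a number field, and let $p\in C(K)$ have infinite order. A general line through $p$ meets $C$ in two further points, and has a unique nontrivial involution fixing those two points. These involutions define a birational involution $\sigma_p$ of $\mathbb P^2_K$ that fixes $C$ pointwise.

Since $p$ is not a flex, [Bl, Proposition 12] says that $\sigma_p$ has degree 3 and that its base points are exactly the five distinct points of
$$B_p=\{p\}\cup\{q\in C(\overline{\mathbb Q}):-2q=p\}.$$
In particular it has no infinitely near base points.

**Lemma 3.1.** *Let $F\subset C(\overline{\mathbb Q})$ be a finite $G$-stable set containing $B_p$. Then $\sigma_p$ lifts to a $K$-automorphism of $(\operatorname{Bl}_F\mathbb P^2)_K$. If $x\in F\setminus B_p$ has infinite order, the lift preserves $E_x$ and acts on it by*
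$$\xi_x\longmapsto2s_x(p)-\xi_x .$$

*Proof.* The first assertion is in [Bl, §6], and we recall the argument. Regularity can be checked over $\overline{\mathbb Q}$. Let $\rho:Y_p\to\mathbb P^2$ be the blow-up of $B_p$. Then $\sigma_p\rho$ is a birational morphism whose inverse is undefined at each point of $B_p$. It therefore factors through $\rho$ [Be, Proposition II.8]. The resulting endomorphism of $Y_p$ has square the identity, so it is an automorphism. It fixes the strict transform of $C$ pointwise, and hence lifts to the blow-up of the remaining points of $F$.

Let $x\in F\setminus B_p$. The differential of $\sigma_p$ at $x$ is the identity on $T_xC$. Since $\sigma_p$ commutes with projection from $p$, the differential also preserves the direction of the line $px$. This direction is transverse to $C$ because $x\notin B_p$. Its eigenvalue is $-1$, because in characteristic zero a nontrivial involution cannot have trivial differential at a fixed point.

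In the linear coordinates $(du,\ 2y_0\,dy-f'(u_0)\,du)$, the differential thus fixes $(1,0)$ and negates $(s_x(p),1)$. It sends $(\xi,1)$ to $(\xi-2s_x(p),-1)$, which gives the formula. ∎

It follows that, whenever both lifts exist and $x\notin B_p\cup B_{p'}$,
$$\sigma_p\sigma_{p'}\ \text{ acts on }E_x\text{ by }\ \xi_x\mapsto\xi_x+2\big(s_x(p)-s_x(p')\big). \tag{3}$$

## 4. The family and the local isomorphisms

### The parameter space

As $m$ runs through the powers of 2, the sets $\{x\in C(\overline{\mathbb Q}):mx=Q\}$ are pairwise disjoint and have uniformly bounded canonical height. By Northcott's theorem, we can fix a power $m$ of 2 such that every point of
$$Z=\{x\in C(\overline{\mathbb Q}):mx=Q\}$$
has degree at least $9D$ over $\mathbb Q$. Put $N=|Z|=m^2$. As $N\ge 9$ is a power of 4, we have $N\ge16$.

Let
$$V=\operatorname{Res}_{Z/\mathbb Q}\mathbb A^1_Z\cong\mathbb A^N_{\mathbb Q}.$$
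Then $V(\mathbb Q)$ is the $\mathbb Q$-vector space of $G$-equivariant functions $Z\to\overline{\mathbb Q}$, and $V(\mathbb Q)\otimes\overline{\mathbb Q}$ is the space of all functions $Z\to\overline{\mathbb Q}$.

### Rational translation vectors

Let $K=\mathbb Q(\sqrt{d_1},\dots,\sqrt{d_r})$ be an admissible field, with points $R_j=(a_j,\sqrt{d_j})\in C(K)$ of infinite order. The group $G$ acts on $R_j$ through a quadratic character $\chi_j$, and $(\chi_1,\dots,\chi_r):G\to\{\pm1\}^r$ is surjective.

In the vector space $C(\overline{\mathbb Q})\otimes\mathbb Q$, the points $Q,R_1,\dots,R_r$ are nonzero eigenvectors for distinct characters of $G$. They are therefore linearly independent. Every point of $Z$ has image $Q/m$ in this space.

For $n\ge1$, put
$$\Omega_n^K=\{\pm nR_1\pm R_2\pm\dots\pm R_r\}\subset C(K).$$
This is a single $G$-orbit of $2^r$ points of infinite order. For $p\in\Omega_n^K$, the points of $B_p$ have image $p$ or $-p/2$ in $C(\overline{\mathbb Q})\otimes\mathbb Q$. Hence
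$$B_p\cap Z=\varnothing. \tag{4}$$
By (2) and (4), we can define
$$\theta_n^K(x)=\sum_{p\in\Omega_n^K}s_x(p)\qquad(x\in Z).$$
This function is $G$-equivariant, so $\theta_n^K\in V(\mathbb Q)$.

**Lemma 4.1.** *The vectors $\theta_n^K-\theta_1^K$, for $n\ge1$, span $V(\mathbb Q)$ over $\mathbb Q$.*

*Proof.* It suffices to show that they span after tensoring with $\overline{\mathbb Q}$. Suppose that $c_x\in\overline{\mathbb Q}$ are such that $\sum_{x\in Z}c_x\theta_n^K(x)$ is independent of $n$. We must show that all the $c_x$ vanish.

Let $\Delta=\{\pm R_2\pm\dots\pm R_r\}$, and consider the rational function on $C_{\overline{\mathbb Q}}$ given by
$$\Phi(z)=\sum_{x\in Z}\ \sum_{b\in\Delta}c_x\big(s_x(b+z)+s_x(b-z)\big).$$
It takes the same value at the infinitely many points $z=nR_1$, so it is constant.

By (2), the function $s_x(b+z)$ has its poles at $z=x-b$ and $z=-2x-b$. The function $s_x(b-z)$ has its poles at $z=b-x$ and $z=b+2x$. Express the images of these four points in terms of $Q,R_1,\dots,R_r$. The coefficients of $Q$ are, respectively,
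$$\frac1m,\qquad-\frac2m,\qquad-\frac1m,\qquad\frac2m .$$

Fix $x_0\in Z$ and $b_0\in\Delta$. Only a pole of the first type can equal $x_0-b_0$. If $x-b=x_0-b_0$, then $b-b_0=x-x_0$ is torsion, so $b=b_0$ and $x=x_0$. Thus $s_{x_0}(b_0+z)$ is the only one of these functions with a pole at $x_0-b_0$. Since $\Phi$ is constant, $c_{x_0}=0$. ∎

### The surfaces

Take the fields $K_i$ of Proposition 2.1. By Lemma 4.1 there is an $n_0$ such that, for each $i$, the vectors $\theta_n^{K_i}-\theta_1^{K_i}$ with $n\le n_0$ span $V(\mathbb Q)$. Define
$$B=\bigcup_{i\in I}\ \bigcup_{n\le n_0}\ \bigcup_{p\in\Omega_n^{K_i}}B_p,\qquad Y=\operatorname{Bl}_{B\cup Z}\mathbb P^2_{\mathbb Q}.$$
The set $B$ is finite and $G$-stable, and it is disjoint from $Z$ by (4). Each $p$ above has degree $2^r$, and $\mathbb Q(p)\subset\mathbb Q(q)$ for every $q\in B_p$. Hence
$$\text{every point of }B\cup Z\text{ has degree at least }9D\text{ over }\mathbb Q. \tag{5}$$

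The coordinates $\xi_x$ are compatible with the action of $G$. They identify an open subset of the exceptional divisor over $Z$ with $\mathbb A^1_Z$. By the definition of Weil restriction, there is a tautological section
$$Z\times V\longrightarrow\mathbb A^1_Z\times V\subset Y\times V .$$
Its image is finite étale over $V$, and so is closed in $Y\times V$. Let $\mathcal X$ be the blow-up of $Y\times V$ along this image.

The morphism $\mathcal X\to V$ is smooth and projective. Its fibre $X_t$ over $t\in V(\mathbb Q)$ is the blow-up of $Y$ along the set $Z_t$ of points
$$\{\xi_x=t(x)\}\in E_x\qquad(x\in Z).$$
Since $V$ is affine, $\mathcal X$ embeds in a projective space over $V$. By flatness, all fibres have the same Hilbert polynomial. This proves Theorem A(1).

### Proof of Theorem A(2)

Fix $i\in I$ and $n\le n_0$. Choose any bijection $p\mapsto p'$ from $\Omega_n^{K_i}$ to $\Omega_1^{K_i}$. All these points are $K_i$-rational. By Lemma 3.1, the product of the maps $\sigma_p\sigma_{p'}$, in any order, is a $K_i$-automorphism of $Y_{K_i}$. By (3), it acts on each $E_x$ with $x\in Z$ by
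$$\xi_x\longmapsto\xi_x+2\big(\theta_n^{K_i}(x)-\theta_1^{K_i}(x)\big).$$

Let $\Lambda_i\subset V(\mathbb Q)$ be the group generated by the vectors $2(\theta_n^{K_i}-\theta_1^{K_i})$ with $n\le n_0$. It is a lattice of rank $N$. If $t'-t\in\Lambda_i$, then a product of the automorphisms above and their inverses carries $Z_t$ to $Z_{t'}$. This product lifts to an isomorphism $(X_t)_{K_i}\cong(X_{t'})_{K_i}$.

Lattices of full rank in a $\mathbb Q$-vector space are commensurable. So $\Lambda=\bigcap_{i\in I}\Lambda_i$ is again a lattice of rank $N$. Choose linear coordinates on $V$ in which $\Lambda=\mathbb Z^N$.

For $t,t'\in\Lambda$, the surfaces $X_t$ and $X_{t'}$ are isomorphic over every $K_i$, that is, over $T$. Pulling back along the adelic point of Proposition 2.1 gives an isomorphism over $\mathbf A$, and hence over each $\mathbb Q_v$. ∎

## 5. The fibres are globally distinct

### Proof of Theorem A(3)

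Let $[k:\mathbb Q]\le D$, and let $\phi:(X_t)_k\to(X_{t'})_k$ be an isomorphism. Write $\pi,\pi'$ for the two morphisms to $\mathbb P^2$, and $H,H'$ for the pullbacks of the class of a line.

*Step 1: $\phi^*H'=H$.* This is the classical argument with Noether's equations over a non-closed field.

The geometric Picard group of $X_t$ has an orthogonal basis consisting of $H$ and the total transforms $e_j$ of the exceptional curves. Here $j$ runs through $B\sqcup Z\sqcup Z_t$. We have $H^2=1$ and $e_j^2=-1$, and the canonical class is $-3H+\sum e_j$. The group $\operatorname{Gal}(\overline{\mathbb Q}/k)$ fixes $H$ and permutes the $e_j$. By (5), each of its orbits on the $e_j$ has at least 9 elements.

Write $\phi^*H'=\delta H-\sum\mu_je_j$. This class is nef, has square 1, and has intersection $-3$ with the canonical class. So $\delta\ge1$, every $\mu_j\ge0$, and
$$\sum\mu_j^2=\delta^2-1,\qquad\sum\mu_j=3(\delta-1).$$
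The class is Galois invariant, because $\phi$ is defined over $k$. Therefore $\mu=\max_j\mu_j$ is attained at least 9 times. It follows that $9\mu^2\le\delta^2-1$, so $3\mu<\delta$. Then
$$\delta^2-1=\sum\mu_j^2\le3\mu(\delta-1)\le\delta(\delta-1).$$
This forces $\delta=1$, and hence $\mu_j=0$ for all $j$.

*Step 2: $t=t'$.* The morphisms $\pi$ and $\pi'$ are given by the complete linear systems $|H|$ and $|H'|$. By Step 1, $\pi'\phi=\alpha\pi$ for some $\alpha\in\operatorname{PGL}_3(k)$.

For both $\pi$ and $\pi'$, the set $Z$ is exactly the set of geometric points whose fibre is reducible. Hence $\alpha(Z)=Z$. The irreducible cubics $C$ and $\alpha(C)$ then share at least 16 points, so they coincide by Bézout's theorem.

The restriction of $\alpha$ to $C$ has the form $z\mapsto\varepsilon z+a$ with $\varepsilon=\pm1$. The point $a=\alpha(O)$ is a flex, so $3a=O$. The equality $\alpha(Z)=Z$ gives $\varepsilon Q+ma=Q$. Since $Q$ has infinite order, $\varepsilon=1$ and $ma=O$. As $m$ is a power of 2, it follows that $a=O$. So $\alpha$ fixes $C$ pointwise and is the identity.

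Consequently $\phi$ commutes with the two blow-down morphisms to $Y_k$. Their centres $Z_t$ and $Z_{t'}$ must then be equal, so $t=t'$. ∎

### Proof of Corollary B

Apply Theorem A with $D=[k:\mathbb Q]$. Every completion of $k$ contains a completion of $\mathbb Q$, so the case $n=2$ follows.

For $n>2$, put $P_t=(X_t)_k\times\mathbb P^{n-2}_k$ for $t\in\mathbb Z^N$. These varieties are $k$-rational and are companions of one another. Their Segre embeddings have the same degree. It remains to show that they are pairwise non-isomorphic.

The geometric Picard group of $P_t$ is $\operatorname{Pic}(X_{t,\overline{\mathbb Q}})\oplus\mathbb Z$. By the Künneth formula, every class with $h^0=1$ lies in the first summand. Conversely, that summand is generated by classes with $h^0=1$, namely the $e_j$ together with $H-e_b-e_{b'}$ for two distinct points $b,b'\in B$. So any isomorphism $\psi:P_t\to P_{t'}$ identifies the first summands.

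In particular, an ample class on $X_{t'}$ pulls back under $\psi$ to a class that is trivial on every $\{x\}\times\mathbb P^{n-2}$. The composite $P_t\to P_{t'}\to(X_{t'})_k$ is therefore constant on these fibres, and it factors through a $k$-morphism $(X_t)_k\to(X_{t'})_k$. The same argument applied to $\psi^{-1}$ gives an inverse morphism. By Theorem A(3), $t=t'$. ∎

## 6. A counterexample of Kodaira dimension zero

This section proves Theorem C and is independent of §§2–5. The cover is now
$$T=\coprod_{d\in\{13,17,221\}}\operatorname{Spec}\mathbb Q(\sqrt d).$$
It has a point over every completion of $\mathbb Q$. Indeed, $17$ is a square in $\mathbb R$, $\mathbb Q_2$ and $\mathbb Q_{13}$, and $13$ is a square in $\mathbb Q_{17}$. At any other prime, one of the units $13$, $17$ and $13\cdot17$ is a square.

### The K3 surface

Let $S/\mathbb Q$ be the Kummer surface of the product of the elliptic curves
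$$y^2=u(u-1)(u-2)\qquad\text{and}\qquad y^2=u(u-1)(u-3).$$
These curves are not geometrically isogenous: the first has complex multiplication, and the second has the non-integral $j$-invariant $21952/9$. Hence $\operatorname{NS}(S_{\overline{\mathbb Q}})\otimes\mathbb Q$ is spanned by the 24 standard rational curves on $S$. These are the 16 exceptional curves and the images of the 8 fibres over 2-torsion points. All of them are defined over $\mathbb Q$, so $G$ acts trivially on $\operatorname{NS}(S_{\overline{\mathbb Q}})$.

We use the following facts from Dinh and Oguiso [DO, §4], as recorded in [DOY, §2, Lemma 2.2]. There are an automorphism $g$ and an involution $\iota$ of $S_{\mathbb C}$ such that:

- (a) both preserve each of two standard curves $L$ and $L'$, which meet transversally in a single point $o$;
- (b) $g$ preserves the holomorphic 2-form, and acts on $L$ by $u\mapsto2u$ in a coordinate for which $o=\infty$;
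- (c) the fixed locus of $\iota$ consists of three rational curves and one curve of genus 4, which has self-intersection 6.

In [DOY], $g$, $L$ and $L'$ are called $f_1$, $C$ and $C_{11}$. The maps $g$ and $\iota$ are a translation and an inversion for elliptic fibrations whose defining fibres and sections consist of standard curves. They are therefore defined over $\mathbb Q$. By (b), the differential of $g$ at $o$ has eigenvalue $1/2$ on $T_oL$ and eigenvalue $2$ on $T_oL'$.

Let $S_d$ be the quadratic twist of $S$ by $\iota$ with respect to $\mathbb Q(\sqrt d)$. By (a), the curves $L,L'$ and the point $o$ descend to $S_d$. Put
$$W=S_{13}\times S_{17}\times S_{221}.$$

**Lemma 6.1.** *Every birational self-map of $W$ over $\mathbb Q$ is an automorphism, and $\operatorname{Aut}_{\mathbb Q}(W)$ is finite.*

*Proof.* We first show that $\operatorname{Aut}_{\mathbb Q}(S_d)$ is finite. The action of $\operatorname{Aut}(S_{\overline{\mathbb Q}})$ on the Néron–Severi group has finite kernel, since a polarized K3 surface has finitely many automorphisms. By (c), the centralizer of $\iota$ fixes a class of positive square. It is therefore finite, by the Hodge index theorem.

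The image of $G$ in the isometry group of $\operatorname{NS}(S_{d,\overline{\mathbb Q}})$ is generated by $\iota^*$. So each $h\in\operatorname{Aut}_{\mathbb Q}(S_d)$ commutes with $\iota$ on the Néron–Severi group. Hence $h\iota h^{-1}$ takes only finitely many values. Since the centralizer of $\iota$ is finite, so is $\operatorname{Aut}_{\mathbb Q}(S_d)$.

A birational self-map of $W_{\overline{\mathbb Q}}$ acts linearly on the regular 2-forms. These have a basis $\omega_1,\omega_2,\omega_3$ pulled back from the factors. A form $\omega$ satisfies $\omega\wedge\omega=0$ exactly when it is a multiple of some $\omega_i$, so these three lines are permuted.

The function field of the $i$th factor consists of the rational functions $h$ with $dh\wedge\omega_i=0$. Thus the map permutes these three subfields. Up to a permutation, it is a product of birational maps between K3 surfaces, and such maps are isomorphisms. This proves the first assertion. It also shows that $\prod_d\operatorname{Aut}_{\mathbb Q}(S_d)$ has index at most 6 in $\operatorname{Aut}_{\mathbb Q}(W)$. ∎

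### Proof of Theorem C

Let $W'$ be the blow-up of $W$ at $(o,o,o)$. For each $d$, choose $\mathbb Q$-linear coordinates $(a_d,b_d)$ on $T_oS_d$ adapted to the decomposition $T_oL\oplus T_oL'$. Together they are homogeneous coordinates on the exceptional divisor $\mathbb P^5\subset W'$. For $n\in\mathbb Z$, consider the geometrically integral cubic
$$\Gamma_n=\{a_{13}a_{17}a_{221}=4^n\,b_{13}b_{17}b_{221}\}\subset\mathbb P^5 .$$
Let $W_n$ be the functorial resolution of $\operatorname{Bl}_{\Gamma_n}W'$. This resolution is projective, is an isomorphism over the smooth locus, and commutes with isomorphisms and field extensions [Ko, Theorem 3.36].

*The $W_n$ are companions.* Over $\mathbb Q(\sqrt d)$, let $g$ act on the factor $S_d$, and act trivially on the other two factors. This automorphism lifts to $W'$. It sends $(a_d,b_d)$ to $(a_d/2,\,2b_d)$, and so carries $\Gamma_n$ to $\Gamma_{n-1}$. Thus all the $W_n$ are isomorphic over $T$, and hence over every completion of $\mathbb Q$.

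*They form infinitely many isomorphism classes.* Blowing up the generic point of $\Gamma_n$ defines a divisorial valuation $\nu_n$ of $\mathbb Q(W)$, which corresponds to a prime divisor on $W_n$. Its centre on $W$ is a point. Its centre on $W'$ is $\Gamma_n$, so the $\nu_n$ are pairwise distinct.

Fix $j\in\mathbb Z$. Let $\mathcal E_j$ be the finite set of valuations of the exceptional prime divisors of $W_j\to W$. By Lemma 6.1, a $\mathbb Q$-isomorphism $W_n\to W_j$ induces an element $h\in\operatorname{Aut}_{\mathbb Q}(W)$. The valuation $h_*\nu_n$ corresponds to a prime divisor on $W_j$, and its centre on $W$ is a point. So it lies in $\mathcal E_j$.

Hence $\nu_n$ belongs to the finite set $\operatorname{Aut}_{\mathbb Q}(W)\cdot\mathcal E_j$. Each isomorphism class therefore contains $W_n$ for only finitely many $n$, and $\mathcal S(W_0)$ is infinite. ∎
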